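\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.45cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\cind}{\textnormal{c-Ind}}
\newcommand{\ord}{\operatorname{Ord}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rR}{\mathrm{R}}
\newcommand{\rT}{\mathrm{T}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
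\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix} #1 & #2 \\ #3 & #4 \end{smallmatrix}\right)}

\begin{document}

\title{Derived right adjoints of parabolic induction: a counterexample}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p\geq 29$, and let $F$ be the unramified quadratic extension of $\bbQ_p$. We give an admissible representation of $\PGL_4(F)$, over a finite field of characteristic $p$, for which the canonical map from derived ordinary parts to the derived right adjoint of parabolic induction is not an isomorphism. As a consequence, Emerton's conjecture on higher ordinary parts is false for $\GL_n(F)$, $n\geq 4$, over every finite field of characteristic $p$.
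\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a $p$-adic connected reductive group, let $P=MN$ be a parabolic subgroup with opposite $P^-$, and let $k$ be a field of characteristic $p$. The functor $\Ind_{P^-}^G$ of \textbf{parabolic induction} has a right adjoint in two settings. On smooth representations it is Vign\'eras' functor $\cR_{P^-}^G$ \cite{Vig}, and on locally admissible representations it is Emerton's functor $\ord_P^G$ of ordinary parts \cite{Em1}. The two agree on admissible representations \cite[Cor. 4.13]{AHV}. We write $\rR^n\cR_{P^-}^G$ and $\rR^n\ord_P^G$ for their derived functors, computed in the smooth and in the locally admissible category respectively.

Emerton also constructed an explicit $\delta$-functor $\rH^\bullet\ord_P^G$. For finite $k$, he conjectured that the canonical maps
$$\theta^n_V:\rR^n\ord_P^G(V)\longrightarrow \rH^n\ord_P^G(V)$$
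are isomorphisms for all locally admissible $V$ \cite[Conj. 3.7.2]{Em2}. This was proved for $\GL_2$ by Emerton and Pa\v{s}k\={u}nas \cite{EP}, and for $\SL_2$ by Kozio\l{} \cite[Thm. A.4]{Koz1}.

In \cite{Koz2}, Kozio\l{} showed that $\rR^n\cR_{P^-}^G(V)\cong\rR^n\ord_P^G(V)$ when $G=\SL_2(\bbQ_p)$, $p\geq5$, and $V$ is absolutely irreducible. Hoff, Meier and Spie\ss{} \cite{HMS} then proved that $\rR^n\cR_{P^-}^G(V)\cong\rH^n\ord_P^G(V)$ for all $G$ and all admissible $V$. They also proved the variant of Emerton's conjecture in which $\ord_P^G$ is derived in the smooth category. Thus what remains of the comparison in \cite{Koz2}, for a general group and a general admissible representation, is the original conjecture. We show that it is false.

\begin{thm*}
Let $p\geq29$, let $F/\bbQ_p$ be the unramified quadratic extension, let $G=\PGL_4(F)$, and let $P$ be the parabolic subgroup of type $(2,2)$. There are a finite field $k$ of characteristic $p$ and an admissible $G$-representation $\Pi$ over $k$ such that the canonical map
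$$\theta_\Pi^n:\rR^n\ord_P^G(\Pi)\longrightarrow\rH^n\ord_P^G(\Pi)\cong\rR^n\cR_{P^-}^G(\Pi)$$
is not an isomorphism for some $n$.
\end{thm*}

\begin{cor*}
Let $p$ and $F$ be as above. Emerton's conjecture fails, over every finite field of characteristic $p$, for every reductive group having a Levi subgroup whose adjoint group has $\PGL_4(F)$ as a simple factor. In particular, for $n\geq4$ it fails for $\GL_n(F)$, for $\SL_n(F)$, and for the unramified unitary group $\mathrm{U}(n,n)$ over $\bbQ_p$.
\end{cor*}

The example is $\Pi=\Ind_P^G((\pi\boxtimes W)\otimes\chi)$. Here $\chi$ is a character, $\pi$ is one of the supersingular representations of $H=\PGL_2(F)$ studied in \cite{BHHMS1,BHHMS2}, and $W\supset\pi$ is cut out of a patched module. It is a union of finite length representations, all of whose constituents are isomorphic (by \cite{Her}). It has infinite length, however, and we do not decide whether the comparison can fail for an irreducible representation. Our method also says nothing about $\GL_3$, or about split groups over $\bbQ_p$.

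The proof goes as follows. For any $H$-representation $\sigma$, the higher ordinary parts of $\Ind_P^G((\pi\boxtimes\sigma)\otimes\chi)$ give a class $\kappa_\sigma\in\Ext^6_{H\times H}(\pi\boxtimes\sigma,\sigma\boxtimes\pi)$, an analogue of the residue of the intertwining operator in \cite{Ols}. If the conjecture holds and $\sigma$ is admissible and finitely generated, then $\kappa_\sigma$ dies on a tensor product of admissible covers of $\pi$ and $\sigma$. On the other hand, $\kappa_\sigma$ induces Poincar\'e duality on the pro-$p$-Iwahori subgroup. We show that these facts are incompatible when $\sigma$ is built from a sufficiently general extension of $W$ by $W$.

\section{Preparation}

\subsection{}
Representations are smooth, with coefficients in a finite field $k$ of characteristic $p$, and Ext groups are taken in the smooth category. For a representation $V$ of $P$, or of a closed subgroup of $P$ containing $N$, put
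$$\cJ^i(V):=\varinjlim_{N_0}\rH^i(N_0,V),$$
where $N_0$ runs over the compact open subgroups of $N$ and the transition maps are corestrictions. These are the derived functors of $\cJ:=\cJ^0$ (compare \cite{Hey}). For fixed $N_0$ we have $\cJ^i(V)=\rH^i(N_0,V)[\rT^{-1}]$, where $\rT$ is the Hecke operator of a strictly contracting central element of $M$. On locally admissible $G$-representations we have $\cJ^i=\rH^i\ord_P^G$ (\cite[\S3]{Em2}, \cite[Thm. A]{HMS}).

We call a locally admissible $V$ \emph{good} if all $\theta_V^n$ are isomorphisms. If two terms of a short exact sequence are good, then so is the third.

\subsection{}
From now on $p\geq 29$, $F/\bbQ_p$ is unramified quadratic, $q:=p^2$, and $H:=\PGL_2(F)$. The Lie algebra of $H$ is simple of dimension $6$ over $\bbQ_p$, and $H$ has no element of order $p$.

Fix a vertex $v_0$ of the tree of $H$ and an oriented edge $e_0$ starting at $v_0$. Let $K_x$ be the stabilizer of a vertex or unoriented edge $x$. For a vertex $v$, let $K_{v,n}$ be the $n$-th principal congruence subgroup, and let $\fm_v$ be the maximal ideal of $k[\![K_{v,1}]\!]$. For an edge $e=\{v,v'\}$ put $K_{e,n}:=K_{v,n}K_{v',n}$, which is uniform for $n\geq2$. We write $V_{x,n}:=V^{K_{x,n}}$, and we omit the subscript $v_0$ in $K$, $K_n$, $V_n$ and $\fm$. Then
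\begin{equation}\label{levels}
V[\fm^{p^{n-1}}]\subset V_n\subset V[\fm^{6p^{n-1}}],\qquad V_{n-1}\subset V_{e_0,n}\subset V_n .
\end{equation}
Let $I_1\subset K_{e_0}$ be the pro-$p$-Iwahori subgroup; its index is prime to $p$.

A representation $V$ is admissible if and only if its Pontryagin dual $V^\vee$ is finitely generated over $k[\![K_1]\!]$. The \emph{rank} of $V$ is the rank of this module. We call $V$ \emph{cofree} if it is admissible and its restrictions to compact open subgroups are injective. We will often use that $\Hom_H(V,Y)$ is finite when $V$ is finitely generated and $Y$ is admissible.

\subsection{}
Let $\cC^0(V,Y)$ be the profinite group of $H$-equivariant families of linear maps $\phi_v:V\to Y$ indexed by vertices. Let $\cC^1(V,Y)$ be the group of equivariant families $h_e:V\to Y$ indexed by oriented edges, with $h_{\bar e}=-h_e$. Put $(d\phi)_{(v,v')}:=\phi_v-\phi_{v'}$ and $\cH^1(V,Y):=\operatorname{coker}d$. If $\varepsilon$ is the orientation character, the tree gives an exact sequence
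\begin{equation}\label{tree}
0\longrightarrow\cind_{K_{e_0}}^H(V\otimes\varepsilon)\longrightarrow\cind_K^H(V)\longrightarrow V\longrightarrow0 .
\end{equation}
Hence, for cofree $Y$, we have $\Ext^1_H(V,Y)=\cH^1(V,Y)$ and $\Ext^2_H(V,Y)=0$. In particular, an extension of a subrepresentation of $V$ by $Y$ comes from an extension of $V$ by $Y$.

A \emph{chain} is a finitely supported family $z=(z_v)$ of vectors of $V$ indexed by vertices. Put $\Sigma z:=\sum z_v$, and call $z$ a \emph{relation} if $\Sigma z=0$. For an edge $e$ pointing away from $v_0$, the \emph{flow} $z(e)$ is the sum of the $z_v$ over the half-tree into which $e$ points. For a relation we use this definition for both orientations. Then $z(\bar e)=-z(e)$, and summing over unoriented edges gives
\begin{equation}\label{parts}
\sum_e(d\phi)_e(z(e))=-\sum_v\phi_v(z_v).
\end{equation}
We write $|e|$ for the distance from $v_0$ to $e$.

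For admissible $V$ and $n\geq2$, define $C_n(V)$ by the subsequence
$$0\longrightarrow\cB_n(V):=\cind_{K_{e_0}}^H(V_{e_0,n}\otimes\varepsilon)\longrightarrow\cA_n(V):=\bigoplus_vV_{v,n}\longrightarrow C_n(V)\longrightarrow0$$
formed from the first two terms of \eqref{tree}. A chain $z\in\cA_n(V)$ vanishes in $C_n(V)$ exactly when it is a relation with $z(e)\in V_{e,n}$ for all $e$. We have $V=\varinjlim C_n(V)$.

\subsection{}
We collect what we need from the global theory in one statement.

\begin{thm}\label{input}
For a suitable finite field $k$, there exist a power series ring $R$ over $k$ and a cofree $H$-representation $W$ with a commuting action of $R$, such that:
\begin{enumerate}
\item $W$ is an injective $R$-module, and each vector is killed by a power of the maximal ideal $\fm_R$;
\item $\pi:=W[\fm_R]$ is absolutely irreducible and supersingular, and $\Hom_H(\pi,W)=k$;
\item $\pi^\vee$ is a Cohen--Macaulay $k[\![K_1]\!]$-module of dimension $2$, and $\Ext^4_{k[\![K_1]\!]}(\pi^\vee,k[\![K_1]\!])$, with the $H$-action of \cite{Koh}, is a twist of $\pi^\vee$.
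\end{enumerate}
\end{thm}

\begin{proof}
Take an irreducible two-dimensional mod $p$ representation of the Galois group of $F$ with parameters $(r_0,r_1)=(14,12)$; it is generic in the sense of \cite[\S1]{BHHMS1}. Globalize it by \cite[App. A]{GK}, and let $\mathbb M$ be the reduction of the minimal patched module with fixed determinant (\cite{CEGGPS}, \cite[\S6]{DL}). As $r_0+r_1$ is even, we may enlarge $k$ and twist so that the center acts trivially. The following facts are known.
\begin{itemize}
\item There is a map $S_\infty\to R_\infty$ of power series rings over $k$ such that $\mathbb M$ is finite free over $S_\infty[\![I_1]\!]$ and flat over $R_\infty$ (\cite[\S8]{BHHMS1}, using \cite{GN}).
\item The closed fiber of $\mathbb M$ is dual to an absolutely irreducible supersingular $\pi$ satisfying (3) (\cite[\S8]{BHHMS1}, \cite[Thm. 3.105]{BHHMS2}, \cite[Thm. 8.2]{HW}; see the summary in \cite[\S1]{BHHMS3}).
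\item For a Serre weight $\varsigma\subset\pi$, the module $\Hom_K(\varsigma,\mathbb M^\vee)^\vee$ is free of rank one over a regular quotient $R_\varsigma$ of $R_\infty$, of dimension $\dim S_\infty$ (\cite{EGS}, \cite[\S8.2]{BHHMS1}).
\end{itemize}
By prime avoidance, choose a system of parameters $\underline y$ in $R_\infty$ for the Cohen--Macaulay module of coinvariants $\mathbb M_{I_1}$ which maps to a regular system of parameters of $R_\varsigma$. Then $R:=R_\infty/\underline y$ is a power series ring, and $\mathbb M/\underline y$ is flat over $R$ and finite free over $k[\![I_1]\!]$. Let $W$ be its dual. Since $\Hom_K(\varsigma,W)$ is a line, so is $\Hom_H(\pi,W)$.
\end{proof}

We fix $k$, $R$, $W$ and $\pi$. Note that $\dim R>0$, since $\pi\neq W$. By (1), the Koszul complex is a finite resolution of $\pi$ by finite sums of copies of $W$. Moreover $W=\bigcup W[\fm_R^t]$ is a union of finite length representations with all constituents isomorphic to $\pi$.

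It follows that $W$ has no ordinary part for the Borel subgroup $B\subset H$. As $W$ is cofree, its higher ordinary parts vanish as well. The Koszul resolution then gives
\begin{equation}\label{cusp}
\rH^i\ord_B^H(\pi)=0\qquad\textnormal{for all } i\geq0 .
\end{equation}

\begin{lemma}\label{subreps}
Every proper subrepresentation of $W^m$ is killed by some nonzero $(r_1,\dots,r_m)\in R^m$, viewed as a map $W^m\to W$.
\end{lemma}

\begin{proof}
For a submodule $J\subset R^m$, let $W^m[J]$ be the common kernel of its elements. Then $W^m/W^m[J]=\Hom_R(J,W)$, and $\Hom_H(\pi,\Hom_R(J,W))=\Hom_R(J,k)$. By induction on the length, each finite length subrepresentation is therefore of the form $W^m[J]$. An arbitrary one is $\bigcup W^m[J_i]$ with $J_i$ decreasing. If $\bigcap J_i=0$, this is all of $W^m$ by Chevalley's lemma.
\end{proof}

\section{Two estimates}

\subsection{Functions on $H$}
We write $C(\Omega)$ for the locally constant functions on a compact open set $\Omega\subset H$, and $C_c(H)$ for the union of these spaces. The proof of the next lemma adapts the use of Moore determinants and controller subgroups in \cite{AWZ,Ard}.

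\begin{lemma}\label{regular}
Let $\cK\subsetneq C_c(H)$ be a subspace stable under left and right translations. Then $\cK\cap C(\Omega)$ is finite for every $\Omega$.
\end{lemma}

\begin{proof}
Suppose not. We may assume that $\Omega$ is bi-invariant under $K_1$. Call a subspace of $C(\Omega)$ \emph{large} if it is infinite, stable under $K_1$ on the right, and stable under some open subgroup on the left. Since $C(\Omega)$ is artinian for the right action of $K_1$, the space $\cK$ contains a minimal large subspace $\cL$. Replace $\Omega$ by the union of the supports of the elements of $\cL$, and put
$$\cO:=\{\phi\in C(\Omega):\phi\cL\subset\cL\}.$$
If the algebra $\cO$ separates points, then $\cL=C(\Omega)$, and so $\cK=C_c(H)$. Hence some class $\Omega'$ of the equivalence relation defined by $\cO$ contains two points $x\neq x'$.

\medskip
\noindent\textit{Step 1. The class $\Omega'$ is open.}

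Let $U\subset K_1$ be its stabilizer under right translation. For $l$ near $1$, the class containing $lx$ and $lx'$ is $l\Omega'=\Omega'x^{-1}lx=\Omega'x'^{-1}lx'$. So $U$ has open normalizer, and it contains $(x^{-1}lx)(x'^{-1}lx')^{-1}$, which is nontrivial for some $l$. As $K_1$ is torsion-free with simple Lie algebra, $U$ is open. Thus $\Omega'$ is open, and its characteristic function lies in $\cO$.

Put $\cL':=\cL\cap C(\Omega')\neq0$. Both $\cL\cap C(\Omega'K_1)$ and $\cL\cap C(\Omega\smallsetminus\Omega'K_1)$ have the stability properties of a large subspace, and $\cL$ is their sum. By minimality, $\cL$ is the direct sum of the right translates of $\cL'$. Therefore $\cL'$ is minimal among the infinite subspaces stable under $U$ on the right and under an open subgroup on the left. Also, any $\phi\in C(\Omega')$ preserving $\cL'$ lies in $\cO$, and so is constant.

\medskip
\noindent\textit{Step 2. There is a nonconstant $\phi\in C(\Omega')$ preserving $\cL'$.}

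Fix a nonzero $X$ in the Lie algebra, and put $\delta(g):=\mathrm{Ad}_gX-\mathrm{Ad}_xX$ for $g\in\Omega'$. These elements span a lattice $\fl$, which has full rank by simplicity. Take $n_0$ large, so that $L:=\exp(p^{n_0}\fl)$ is uniform and preserves $\cL'$ on the left. The dual $A$ of $\cL'$ is a quotient of the space of measures on $\Omega'$, and it is a finitely generated, infinite $k[\![L]\!]$-module. Give it the adic filtration $\nu_A$, and let $\fp$ be a non-maximal minimal prime of the support of $\gr A$ over the polynomial ring $\gr k[\![L]\!]$.

We microlocalize at the set $T$ of elements with symbol outside $\fp$ (see \cite{Li}, \cite[\S4]{AWZ}). This gives $A$ the filtration $\nu(a)=\sup_{t\in T}(\nu_A(ta)-\deg t)$, whose graded module embeds in the homogeneous localization of $\gr A$ at $\fp$. The submodule $\{\nu=\infty\}$ has infinite index and is stable under $U$. By minimality of $\cL'$, it is zero.

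Choose a basis of $\fl$, with corresponding generators $1+b_i$ of $L$ and symbols $X_i$ of $b_i$, such that $X_1,\dots,X_r$ are $\bbF_p$-independent modulo $\fp$ and $X_{r+1},\dots,X_6\in\fp$. Then $r\geq1$. Let $\phi_i:\Omega'\to\bbF_p$ be the coordinates of $\delta$ modulo $p\fl$. They are nonconstant.

For large $n$, the Campbell--Hausdorff formula gives
$$\exp(-p^n\mathrm{Ad}_xX)\,g\exp(p^nX)\in\exp(p^{n+1}\fl)\exp(p^n\delta(g))\,g\qquad(g\in\Omega').$$
Apply this two-sided translation to a measure $y$ which kills $\cL'$. Writing $Q=p^{n-n_0}$, and $y_i\in A$ for the class of $\phi_iy$, we obtain $\nu(\sum_ib_i^Qy_i)\geq2Q$.

For $i>r$, the symbol $X_i$ is nilpotent on the localization of $\gr A$. So $\nu(b_i^Qy_i)\geq(1+\epsilon)Q$ for a fixed $\epsilon>0$ and large $Q$. If $j:=\min_{i\leq r}\nu(y_i)$ were finite, the symbols in degree $j$ would satisfy $\sum_{i\leq r}X_i^Q\bar y_i=0$ for all large $Q$. This is impossible: the Moore determinant $\det(X_i^{Qp^l})_{1\leq i\leq r,\,0\leq l<r}$ is a product of nonzero $\bbF_p$-combinations of $X_1,\dots,X_r$, hence lies outside $\fp$. Therefore $y_1=0$ for every $y$, which means $\phi_1\cL'\subset\cL'$. This contradicts Step 1.
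\end{proof}

\subsection{Generating $\pi$}

\begin{lemma}\label{generation}
There is an integer $\rho\geq1$ such that $\pi_{n+1}\subset\sum_{d(v_0,v)\leq\rho}\pi_{v,n-2}$ for all large $n$.
\end{lemma}

\begin{proof}
Put $\cM:=\pi^\vee$, and let $v$ run over the $q+1$ neighbors of $v_0$. We will show that
\begin{equation}\label{double}
\bigcap_v\fm_v^a\cM\subset\fm^{2a}\cM\qquad\textnormal{for all large }a .
\end{equation}
Dually $\pi[\fm^{2a}]\subset\sum_v\pi[\fm_v^a]$. Iterating $\rho$ times, with $2^\rho\geq6p^3$, gives the lemma by \eqref{levels}.

Since $\cM$ is pure, it has a good filtration for which $\gr\cM$ is pure of dimension $2$ over the polynomial ring $S:=\gr k[\![K_1]\!]$ \cite[\S3]{Bj}. We extend scalars to $\overline k$ in all graded objects. Filter $\gr\cM$ by graded submodules so that each quotient $Q$ is torsion-free of rank one over a two-dimensional domain $S/\fp$. The submodule $\gr(\fm_v^a\cM)\subset\gr\cM$ induces submodules $Q_v^a\subset Q$. As $v$ is conjugate to $v_0$, we have
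\begin{equation}\label{volume}
\sum_Q\dim Q/Q_v^a=\dim\cM/\fm^a\cM=\frac{a^2}2\sum_Q\deg Q+O(a).
\end{equation}

Let $\fn_v\subset\fb_v\subset S_1$ be spanned by the images of $K_{v,2}$ and of $K_{v,1}\cap K_1$. They come from the Borel subalgebra attached to $v$ and its nilradical. So $\fn_v+\fb_{v'}=\fn_v+\fn_{v'}+\fn_{v''}=S_1$ for distinct $v,v',v''$. Give weight $w=p$ to elements of $\fn_v$, weight $1$ to elements of $\fb_v$, and weight $1/p$ to arbitrary linear forms.

Given linear parameters $x,y$ for $S/\fp$ with such weights, let $\fa\subset\overline k[x,y]$ be spanned by the monomials of weight at least $a+2$. Since $K_{v,2}=K_{v,1}^p$ and $K_1^p\subset K_{v,1}$, we have
\begin{equation}\label{monomial}
\fa Q\subset Q_v^a,\qquad\dim Q/\fa Q=\frac{\deg Q}{w(x)w(y)}\cdot\frac{a^2}2+O(a).
\end{equation}
For each $Q$ and $v$, we choose $x,y$ as follows, and we compute $\lambda:=\sum_v(w(x)w(y))^{-1}$.
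\begin{itemize}
\item[(i)] No $\fn_v$ lies in $\fp$. Take $x=x_v\in\fn_v$ and $y$ generic. Then $\lambda=q+1$. As no three $\fn_v$ have a common zero, we may assume that no three $x_v$ vanish at a point of the curve $\operatorname{Proj}S/\fp$.
\item[(ii)] Some $\fb_v$ lies in $\fp$. Use weights $(1/p,1/p)$ for this $v$, and $(p,p)$ for the others. Again $\lambda=q+1$.
\item[(iii)] Some $\fn_v$ lies in $\fp$, but no $\fb_{v'}$ does. Use weights $(1,1/p)$ for $v$. For the others use $(p,1)$, with at most one exception, where we use $(1,1)$. Then $\lambda\leq2p+1<q+1$.
\end{itemize}
Sum \eqref{volume} over $v$ and compare with \eqref{monomial}. We find that (iii) does not occur, and that $\dim Q_v^a/\fa Q=O(a)$ for all $Q$ and $v$.

Suppose \eqref{double} fails. Taking a symbol, we get a $Q$ and a nonzero $\mu\in\bigcap_vQ_v^a$ of degree $\nu\leq2a+O(1)$. Embed $Q$, up to a shift, in the normalization of $S/\fp$. This is a graded free module over each $\overline k[x,y]$. If a coordinate of $\mu$ involves a monomial of weight $a-t$, then the products of $\mu$ with the monomials of weight less than $t$ are independent in $Q_v^a/\fa Q$. So all monomials occurring in $\mu$ have weight at least $a-O(\sqrt a)$.

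In case (ii), this gives $\nu/p\geq a-O(\sqrt a)$. In case (i), it shows that $\mu$ is divisible by every $x_v^i$, where $pi+\nu/p\geq a-O(\sqrt a)$. Counting zeros on the normalized curve gives $2\nu\geq(q+1)i-O(1)$, and hence $3\nu\geq pa-O(\sqrt a)$. Both conclusions are absurd for large $a$.
\end{proof}

\section{Some Ext calculations}

\subsection{Detecting extensions}
Let $V$ be an $H$-representation generated by a finite $K$-stable subspace $D$, and let $s:V\to X$ be a map to an admissible representation. A \emph{$D$-chain} is a chain with $z_{gv_0}\in gD$ for all $g$. Given integers $a\geq2$ and $\rho\geq1$, let $\cZ_n$ be the $K$-stable space of $D$-chains such that
$$s(z(e))\in X_{e,\,\max(a,\,n-\lfloor|e|/\rho\rfloor)}\qquad\textnormal{for all }e .$$
We say that $s$ \emph{has deep relations} if, for some $D,a,\rho,b$ and infinitely many $n$, there is a relation $z\in\cZ_{n+b}$ with $s(z(e))\notin X_{e,n}$ for some $e$.

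\begin{lemma}\label{criterion}
Suppose $s$ has deep relations. If $Y$ is cofree and $Y_0\subsetneq Y$ is a subrepresentation, then the map $\cC^1(X,Y)\to\cH^1(V,Y/Y_0)$, $h\mapsto hs$, has infinite image.
\end{lemma}

\begin{proof}
Suppose not. The pairs $(h,\phi)$ with $hs=d\phi$ in $\cC^1(V,Y/Y_0)$ form a profinite group, whose projection to $\cC^1(X,Y)$ is open. The same is true of the open subgroup where $\phi_{v_0}(D)=0$. By \eqref{parts}, if $n$ is large and $h_{e_0}$ kills $X_{e_0,n-2}$, then
\begin{equation}\label{vanish}
\sum_eh_e(s(z(e)))\in Y_0\qquad\textnormal{for every $D$-chain $z$ which is a relation.}
\end{equation}

Take $n$ and $z$ as in the definition. Let $\ell$ be a linear form on $X/X_{e_0,n-2}$, and put
$$f_\ell(g):=\ell\big(g^{-1}s(z(ge_0))\big).$$
This function is supported in $\Omega:=\{g:|ge_0|\leq(b+2)\rho\}$, which does not depend on $n$.

Let $\iota:C_c(H)\to Y$ be equivariant for left translation. Define a $K_1$-linear map $h':X\to Y$ by applying $\iota$ to the function $u\mapsto\ell(u^{-1}x)$ on $K_1$. Summing over $g\in H/K_1$, put
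$$h_e:=\sum_{ge_0=e}gh'g^{-1}-\sum_{ge_0=\bar e}gh'g^{-1}.$$
For this $h$, the sum in \eqref{vanish} is $\iota(f_\ell)$. So $f_\ell$ lies in $\cK:=\bigcap_\iota\iota^{-1}(Y_0)$.

The space $\cK$ is stable under both translations. It is proper, because the images of the maps $\iota$ span the cofree representation $Y$. By Lemma \ref{regular}, there is a $t$ independent of $n$ such that $\fm^t$ kills all $f_\ell$ under right translation. Thus $x:=g^{-1}s(z(ge_0))$ satisfies $\fm^tx\subset X_{e_0,n-2}$ for every $g$. For large $n$ we have $t+6p^{n-3}\leq p^{n-2}$, and \eqref{levels} gives $x\in X_{e_0,n}$. This contradicts the choice of $z$.
\end{proof}

\subsection{Constructing chains}
We abbreviate $\cA_m(W)$, $\cB_m(W)$, $C_m(W)$ to $\cA_m$, $\cB_m$, $C_m$.

\begin{lemma}\label{compact}
Let $n\geq m\geq2$.
\begin{enumerate}
\item For $i>0$, the map $\rH^i(K_n,\cA_m)\to\rH^i(K_{n+1},\cA_{m+1})$ is zero, and likewise for $\cB$.
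\item If $z\in\cA_m$ is fixed by $K_n$, then $z(e)\in W_{e,\max(m+1,\,n-|e|)}$ for all $e$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Shapiro's lemma, it suffices to consider
$$\rH^i(K_n\cap K_x,W_{x,m})\longrightarrow\rH^i(K_{n+1}\cap K_x,W_{x,m+1})$$
for a vertex or edge $x$. The group $J:=K_n\cap K_{x,m}$ is uniform, and $J^p=K_{n+1}\cap K_{x,m+1}$. Since $W_{x,m+1}$ is injective over $(K_{n+1}\cap K_x)/J^p$, the target embeds in $\rH^i(J^p,k)\otimes W_{x,m+1}$. The restriction $\rH^i(J,k)\to\rH^i(J^p,k)$ is zero, as the cohomology of a uniform group is generated in degree one.

(2) Let $v_1$ be a neighbor of $v_0$, and suppose $n>m$. For every vertex $u$ in the branch through $v_1$, the Iwahori decomposition along an apartment containing $v_0$ and $u$ gives $K_{v_1,n-1}=K_n\cdot(K_{v_1,n-1}\cap K_{u,m})$. So the part of $z$ on this branch is fixed by $K_{v_1,n-1}$. If $n=m$, applying this with $n+1$ shows that it is fixed by $K_{v_1,m}$. Now iterate along the path to the far endpoint of $e$, and use \eqref{levels}.
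\end{proof}

Let $0\to C_m\to V^{(m)}\to\pi\to0$ be an extension, and suppose the natural map $C_m\to W$ extends to $s:V^{(m)}\to W$. For $n\geq m$, let $V^{(n)}$ be the pushout along $C_m\to C_n$; the map $s$ extends to it. Take $V:=V^{(m+3)}$, and take $D$ to contain the summand $W_{m+3}$ of $\cA_{m+3}$.

\begin{lemma}\label{taper}
There are $a$ and $\rho$ such that, for all large $n$:
\begin{enumerate}
\item the image of $(V^{(m+2)})^{K_{n+2}}$ in $\pi$ contains $\pi_n$;
\item the image of $C_{m+2}^{K_n}$ in $V$ lies in $\Sigma(\cA_{m+3}\cap\cZ_{n+1})$;
\item the image of $(V^{(m+2)})^{K_n}$ in $V$ lies in $\Sigma\cZ_{n+a}$.
\end{enumerate}
Similarly, if $s$ is the identity of $V=\pi$, then $\pi_n\subset\Sigma\cZ_{n+a}$ for suitable $a,\rho$ and all large $n$.
\end{lemma}

\begin{proof}
Two applications of Lemma \ref{compact}(1) show that $\rH^1(K_n,C_m)\to\rH^1(K_{n+2},C_{m+2})$ is zero, which gives (1). One application shows that the image of $C_{m+2}^{K_n}$ in $C_{m+3}$ lifts to $\cA_{m+3}^{K_{n+1}}$. With Lemma \ref{compact}(2), this gives (2) once $a\geq m+4$.

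For (3), take $\rho$ as in Lemma \ref{generation}, valid for $n\geq n_0$, where $n_0\geq m+2$. Since $\pi_{n_0}$ is finite, (2) shows that (3) holds for $n_0$ if $a$ is large. We also take $a>\rho$, and argue by induction.

Let $x\in V^{(m+2)}$ be fixed by $K_{n+1}$. By Lemma \ref{generation} and (1), we can write
$$x=y+\sum_{d(v_0,v)\leq\rho}x_v,$$
where $x_v$ is fixed by $K_{v,n}$ and $y\in C_{m+2}^{K_{n+\rho}}$. Part (2) deals with $y$. By induction, the image of $x_v$ is $\Sigma z$ for a chain $z$ satisfying the conditions of $\cZ_{n+a}$ with base point $v$. Moving the base point to $v_0$ changes $|e|$ by at most $\rho$. It changes the flow only on the path from $v_0$ to $v$, where $z(e)$ becomes $\Sigma z-z(e)$, and there $s(x_v)\in W_{e,n+\rho}$. Hence $z\in\cZ_{n+1+a}$.

For $V=\pi$ the same induction applies, with $y=0$.
\end{proof}

\subsection{Extensions of $\pi$}

\begin{propn}\label{leak}
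If $Y$ is cofree and $Y_0\subsetneq Y$, then $\cH^1(\pi,Y)\to\cH^1(\pi,Y/Y_0)$ has infinite image.
\end{propn}

\begin{proof}
By Lemma \ref{criterion}, it suffices to show that the identity of $\pi$ has deep relations. Suppose not. Let $\mathcal N_n$ be the space of $D$-chains which are relations and satisfy $z(e)\in\pi_{e,n}$ for all $e$. It is stable under $H$.

Let $n$ be large and $z\in\mathcal N_{n+1}$. For each edge, apply Lemma \ref{taper} at one of its endpoints to get a chain $t_e$ with $\Sigma t_e=z(e)$. We take $t_{\bar e}=-t_e$, and $t_e=0$ if $z(e)=0$. Viewing $z_v$ as a chain supported at $v$, we have
$$z=\sum_v\Big(z_v+\sum_{e\textnormal{ starts at }v}t_e\Big).$$
Each summand is a relation, and is a translate of an element of $\cZ_{n+a+2}$. By our assumption it lies in $\mathcal N_n$. So $\mathcal N_{n+1}=\mathcal N_n$ for large $n$, and a single $\mathcal N_n$ contains all relations.

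Then $\cind_K^H(D)\to C_n(\pi)$ factors through $\pi$. Thus $\pi$ is a direct summand of $C_n(\pi)$, and so is finitely presented. But for $F$ quadratic over $\bbQ_p$, irreducible supersingular representations of $\GL_2(F)$ are not finitely presented, by a theorem of Schraen \cite{Sch}.
\end{proof}

\begin{cor}\label{free}
There is a class $c\in\Ext^1_H(\pi,W)$ whose annihilator in $R$ is zero.
\end{cor}

\begin{proof}
Taking $Y_0=W[r]$ in Proposition \ref{leak} shows that the profinite $R$-module $\Ext^1_H(\pi,W)$ is faithful. So it suffices to show that a profinite torsion $R$-module $\cE$ is killed by a nonzero element. We use induction on the largest dimension $\delta$ of a cyclic submodule.

The sets $\{x:\dim_kRx/\fm_R^tx\leq Ct^\delta\textnormal{ for all }t\geq1\}$, for $C\geq1$, are closed and cover $\cE$. By Baire's theorem, one of them contains an open coset. The $\delta$-dimensional multiplicity of $Rx$ is subadditive in $x$, so it is bounded on $\cE$, say by $C'$. Hence $\cE$ has at most $C'$ associated primes of dimension $\delta$. If $r\neq0$ lies in the product of their $C'$-th powers, then the cyclic submodules of $r\cE$ have smaller dimension, and vanish if $\delta=0$.
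\end{proof}

\begin{lemma}\label{embed}
Every finite successive extension $X$ of copies of $W$ embeds in a finitely generated representation which is a finite successive extension of copies of $W$ and $\pi$.
\end{lemma}

\begin{proof}
Let $\widetilde W$ be the extension with class $c$. If a finitely generated subrepresentation surjects onto $\pi$, then $c$ comes from its intersection with $W$. By Lemma \ref{subreps}, this intersection is $W$. So $\widetilde W$ is finitely generated.

In general take $W\subset X$, and by induction embed $X/W$ in a representation $\sigma'$ of the required kind. Lift the class of $X$ to $\Ext^1_H(\sigma',W)$, and push out along $W\subset\widetilde W$.
\end{proof}

\begin{lemma}\label{rigid}
Let $Y$ be an extension of $W$ by $W$. There is an extension $0\to W^2\to X\to Y\to0$ such that $\Hom_H(V,X)\to\Hom_H(V,Y)$ has finite image for every admissible $V$.
\end{lemma}

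\begin{proof}
Choose $\tilde c\in\Ext^1_H(W,W)$ restricting to $c$. We claim that only finitely many $\alpha\in\Hom_H(V,W)$ satisfy $\alpha^*\tilde c=0$. Granting this, define $X$ by two classes in $\Ext^1_H(Y,W)$: the pullback of $\tilde c$ from the quotient $W$, and a class restricting to $\tilde c$ on the subrepresentation $W$. The claim, applied to the quotient and then to the subrepresentation, gives the lemma.

First, if $V_0$ has finite length and all constituents $\pi$, then the map
$$R\otimes_k\Hom_H(V_0,W)\longrightarrow\Ext^1_H(V_0,W),\qquad r\otimes\alpha\longmapsto r\,\alpha^*\tilde c,$$
is injective. Indeed, write $V_0/V_0'=\pi$. By induction, an element of the kernel has the form $r\otimes(V_0\to\pi\subset W)$. Then $rc$ lies in the image of the finite $R$-module $\Hom_H(V_0',W)$, so $r=0$.

Now let $\alpha_1,\dots,\alpha_m$ be $k$-independent, with $\alpha_i^*\tilde c=0$ and common kernel $V'$. They remain independent on a finite length subrepresentation of $V/V'\subset W^m$. So the pullbacks of $\tilde c$ to $\Ext^1_H(V/V',W)$ are $R$-independent. They come from maps $V'\to W$, which are then $R$-independent as well. By Lemma \ref{subreps}, these define a surjection $V'\to W^m$. Thus $m$ is at most the rank of $V$.
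\end{proof}

\subsection{Extensions by $\pi$}
For admissible $V$, put
$$\Xi(V):=\varinjlim_n\Ext^5_H(C_n(V),\pi)^*.$$
All the groups $\Ext^i_H(C_n(V),\pi)$ are finite, so $\Ext^5_H(V,\pi)$ is the linear dual of $\Xi(V)$.

\begin{lemma}\label{lift}
If $E\to W$ is a surjection with $E$ admissible, then $\Xi(E)\to\Xi(W)$ has infinite image.
\end{lemma}

\begin{proof}
Let $U$ be a compact open subgroup. For admissible $V$, let $V^\dagger$ and $\pi'$ be the Pontryagin duals of
$$\Hom_H(C_c(H),V)=\Hom_U(C(U),V)\quad\textnormal{and}\quad\Ext^4_H(C_c(H),\pi)=\Ext^4_U(C(U),\pi),$$
with $H$ acting through right translation. They are admissible, $W^\dagger$ is cofree, and $\pi'$ is a twist of $\pi$ by Theorem \ref{input}(3).

Composition gives a map $\Ext^4_U(V,\pi)\to\Hom_U(\pi',V^\dagger)$. It is compatible with restriction and conjugation, and it is bijective for cofree $V$. Since $\pi|_U$ has injective dimension $4$, the sequence \eqref{tree} yields a natural map $\Ext^5_H(V,\pi)\to\cH^1(\pi',V^\dagger)$, bijective for $V=W$.

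The map $W^\dagger\to E^\dagger$ is nonzero, since $\Hom_{k[\![K_1]\!]}(-,k[\![K_1]\!])$ turns $W^\vee\subset E^\vee$ into a map with torsion cokernel. Let $Y_0$ be its kernel. The map $\cH^1(\pi',W^\dagger/Y_0)\to\cH^1(\pi',E^\dagger)$ has finite kernel, because $\pi'$ is finitely generated. By Proposition \ref{leak}, the map $\Ext^5_H(W,\pi)\to\Ext^5_H(E,\pi)$ has infinite image. Now dualize.
\end{proof}

\section{Ordinary parts calculations}

Let $G=\PGL_4(F)$, with $P=MN$ upper triangular of type $(2,2)$. We identify $N$ with $\mathrm M_2(F)$, and write $(a,d)$ for elements of $M$. The center of $M$ is $Z=\{(a,1):a\in F^\times\}$, and $M/Z=H\times H$. We use $(p,1)$ to define $\rT$. Let $\omega:F^\times\to\bbF_p^\times$ be the reduction of the norm on units, with $\omega(p)=1$. For any $H$-representation $\sigma$, put
$$\chi(a,d):=\omega(\det a/\det d),\qquad\Pi(\sigma):=\Ind_P^G\big((\pi\boxtimes\sigma)\otimes\chi\big),\qquad V_\sigma:=\Pi(\sigma)|_P\otimes\chi .$$

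\subsection{An extension class}
For $f\in V_\sigma$, put $\Phi_f(n):=f\sm011n$, viewed as an element of $\sigma\boxtimes\pi$. Then $N$ acts on $\Phi_f$ by translation, and $((a,d)\Phi)(n)=(a,d)\Phi(a^{-1}nd)$. If $f(1)=x\otimes y$, the identity $\sm011n=\sm{-n^{-1}}10n\sm10{n^{-1}}1$ gives
\begin{equation}\label{germ}
\Phi_f(n)=\omega(\det n)^{-2}\,ny\otimes n^{-1}x\qquad\textnormal{for $n$ invertible and $n^{-1}$ small.}
\end{equation}

\begin{lemma}\label{bruhat}
We have $\cJ^0(V_\sigma)=\sigma\boxtimes\pi$ and $\cJ^8(V_\sigma)=\pi\boxtimes\sigma$, and the other $\cJ^i(V_\sigma)$ vanish.
\end{lemma}

\begin{proof}
We use the Bruhat filtration, as in \cite{Hau}. The open cell gives $C_c(N,\sigma\boxtimes\pi)$, which contributes $\sigma\boxtimes\pi$ in degree $0$. The closed cell gives $(\pi\boxtimes\sigma)\otimes\chi^2$. This contributes $\pi\boxtimes\sigma$ in degree $8$, because $\cJ^i(k)$ is $\chi^{-2}$ for $i=8$ and zero otherwise \cite[\S3.5, \S3.6]{Em2}.

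As a representation of $N\rtimes(p,1)^{\mathbb Z}$, the middle piece is the space of sections of a sheaf on $\mathbb P^1(F)^2$. Its stalks are $M$-conjugates of $C_c(F)\otimes\pi\otimes\sigma\otimes k$, where the four root groups of $N$ act on the four factors separately. On $\pi$, the action is that of the unipotent radical of $B$ and of $\sm p001$. By the K\"unneth formula and \eqref{cusp}, all $\cJ^i$ vanish on the stalks, hence on the sections.
\end{proof}

Let $M'$ be a closed subgroup of $M$ containing $Z$. Let $V$ be a representation of $N\rtimes M'$ such that $\cJ^i(V)=0$ for $i\neq0,8$, with $Z$ acting trivially in these two degrees. The cohomology of $Z$ with trivial coefficients ends in degree $3$, and $\rH^3(Z,k)=k$. So the complex $\Psi(V):=\rR\Gamma(Z,\rR\cJ(V))$ has cohomology $\cJ^0(V)$ in degree $3$, $\cJ^8(V)$ in degree $8$, and nothing in between. Its truncation to these degrees defines
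$$\kappa(V)\in\Ext^6_{M'/Z}\big(\cJ^8(V),\cJ^0(V)\big).$$

This class is natural in $V$ and compatible with shrinking $M'$. A short exact sequence of such representations gives short exact sequences of the complexes, of their cohomology, and of their truncations. Hence $\kappa$ also commutes with connecting morphisms, up to sign. We put
$$\kappa_\sigma:=\kappa(V_\sigma)\in\Ext^6_{H\times H}(\pi\boxtimes\sigma,\sigma\boxtimes\pi).$$

\begin{lemma}\label{covers}
Suppose $\sigma$ is admissible and finitely generated, and $\Pi(\sigma)$ is good. Then there are surjections $E_1\to\pi$ and $E_2\to\sigma$, with $E_1,E_2$ admissible and finitely generated, such that $\kappa_\sigma$ pulls back to zero on $E_1\boxtimes E_2$.
\end{lemma}

\begin{proof}
Let $I^\bullet$ be an injective resolution of $\Pi(\sigma)$ in the locally admissible category. By assumption, $\rR\cJ(V_\sigma)$ is represented by $\ord_P^G(I^\bullet)\otimes\chi$. Its terms $J$ are injective locally admissible $M$-representations.

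Such a $J$ is $Z$-acyclic. Indeed, let $\mathcal F$ be the space of locally constant functions on the profinite completion of $F^\times$, with $M$ acting through $\det a/\det d$. Then $J$ is a summand of $J\otimes\mathcal F$. Since $k$ is finite and $p$ is odd, the latter is an injective discrete module for the profinite completion $\widehat Z$. Finally, $Z$ and $\widehat Z$ have the same cohomology on discrete $k[\widehat Z]$-modules.

Thus $\Psi(V_\sigma)$ is represented by a complex of locally admissible representations of $H\times H$. The class $\kappa_\sigma$ pulls back to zero on its space $\mathcal Y$ of $8$-cocycles.

Take $0\neq x\in\pi$ and generators $y_1,\dots,y_m$ of $\sigma$, and lift $x\otimes y_i$ to $\xi_i\in\mathcal Y$. Put $E_1:=k[H\times1]\cdot(\xi_i)_i\subset\mathcal Y^m$ and $E_2:=\bigoplus_ik[1\times H]\,\xi_i$. Each lies in an admissible representation of $H\times H$ and is fixed by an open subgroup of the other factor, so it is admissible. The surjection $E_1\boxtimes E_2\to\pi\boxtimes\sigma$ factors through $\mathcal Y$.
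\end{proof}

\subsection{Nondegeneracy}
Suppose $C$ has a finite resolution by representations compactly induced from finite-dimensional representations of compact open subgroups. The groups $\Ext^i_H(C,\pi)$ are then finite, and Frobenius reciprocity gives
$$\Ext^\bullet_{H\times H}(V\boxtimes C,V'\boxtimes\pi)=\Ext^\bullet_H(V,V')\otimes\Ext^\bullet_H(C,\pi)$$
for all $V,V'$. Contraction with $\kappa_C$ defines maps
$$\beta:\Ext^i_H(C,\pi)^*\longrightarrow\Ext^{6-i}_H(\pi,C).$$
They are natural in $C$ and commute with connecting maps up to sign. In the limit we get a natural map $\beta_V:\Xi(V)\to\Ext^1_H(\pi,V)$ for admissible $V$.

Let $\widetilde I\subset\GL_2(F)$ and $M_1\subset M$ be the preimages of $I_1$ and $I_1\times I_1$. Given $I_1$-representations $\alpha$ and $E$, let $\cV(\alpha,E)$ be the space of locally constant functions $N\to E\boxtimes\alpha$ which agree, outside a compact set, with a sum of functions
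$$n\longmapsto\mathbf 1_{\widetilde I}(n)\,\omega(\det n)^{-2}\,ny\otimes n^{-1}x\qquad(x\in\alpha,\ y\in E).$$
This is a representation of $N\rtimes M_1$, and an extension of $(\alpha\boxtimes E)\otimes\chi^2$ by $C_c(N,E\boxtimes\alpha)$. So it has a class $\kappa_{\alpha,E}\in\Ext^6_{I_1\times I_1}(\alpha\boxtimes E,E\boxtimes\alpha)$.

\begin{lemma}\label{duality}
For finite-dimensional $\alpha$ and $E$, contraction with $\kappa_{\alpha,E}$ gives isomorphisms $\Ext^i_{I_1}(E,\alpha)^*\cong\Ext^{6-i}_{I_1}(\alpha,E)$.
\end{lemma}

\begin{proof}
By the five lemma we may take $E=k$. By Poincar\'e duality, the transposed maps form, up to signs, an endomorphism of the universal $\delta$-functor $\alpha\mapsto\rH^\bullet(I_1,\alpha)$. This is a scalar. So it suffices to show that $\kappa_{k,k}$ restricts nontrivially to $I_1\times1$. Assume the contrary.

Write $\widetilde I=p^{\mathbb Z}\times A$ with $A=\mu_{q-1}(1+\fP)$, where $\fP\subset\mathrm M_2(F)$ is the radical of the Iwahori order. The group $N\rtimes\widetilde I$ acts on $\cV:=\cV(k,k)$ through affine transformations of $N$. Since $I_1$ has cohomological dimension $6$, our assumption implies that $\rH^8(I_1,\Psi(\cV))\to\cJ^8(\cV)=k$ is onto. Hence there is a class
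$$x\in\rH^8(\fP\rtimes A,\cV),\qquad\rT x=x,$$
whose image $t\in\rH^8(\fP\rtimes A,\chi^2)$ restricts nontrivially to $\fP$.

The stabilizer $S_n\subset\fP\rtimes A$ of a point $n\in N$ projects isomorphically to an open subgroup of $A$. Evaluating $x$ at $n$ gives an element of $\rH^8(S_n,k)$, which corestriction identifies with $\rH^8(A,k)=k$. This element depends only on the orbit $O$ of $n$; call it $x(O)$. Mackey's formula reads
$$(\rT x)(O)=\sum_{pO'\subset O}x(O').$$
So the sum of the $x(O)$ over $O\subset p^{-j}\fP$ is independent of $j\geq0$. For large $j$, the only orbit in $p^{-j-1}\fP\smallsetminus p^{-j}\fP$ which can contribute is $p^{-j}A$. Therefore $t$ restricts to zero on $S:=S_{p^{-j}}$ for all large $j$.

However, $S$ consists of the maps $n\mapsto(1-p^jy)n+y$ with $y\in\fP$. Choose $m\geq1$ such that $t$ is inflated from the quotient by $p^m\fP\rtimes(1+p^m\fP)$, and take $j>m$. Then $t|_S$ and $t|_\fP$ are inflated from the same class in $\rH^8(\fP/p^m\fP,k)$, through surjections onto $\fP/p^{m+1}\fP$. On the latter group, this class becomes a multiple of the product of a basis of $\rH^1$. That product is nonzero on both of the uniform groups $S$ and $\fP$. Hence $t|_S\neq0$, a contradiction.
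\end{proof}

\begin{propn}\label{nondeg}
For large $n$ and nonzero $\eta\in\Ext^5_H(C_n,\pi)^*$, the class $\beta(\eta)$ has nonzero image in $\Ext^1_{I_1}(\pi_{n+1},C_n)$.
\end{propn}

\begin{proof}
Put $E:=W_{e_0,n}$ and $\sigma:=\cind_{I_1}^H(E)$. Let $i:E\to\sigma$ and $j:\sigma\to E$ be the natural $I_1$-maps.

\medskip
\noindent\textit{Step 1. We have $(j\boxtimes1)\circ\kappa_\sigma\circ(1\boxtimes i)=\kappa_{\pi,E}$.}

Let $V'\subset V_\sigma$ consist of those $f$ with $f(1)\in\pi\boxtimes E$. By naturality, it suffices to show that $f\mapsto(j\boxtimes1)\Phi_f$ maps $V'$ to $\cV(\pi,E)$, compatibly with the quotient $\pi\boxtimes E$.

For $u\in N$, write $\sm011u=\sm a*0dg$ with $g\in\GL_4(\cO_F)$. If $(j\boxtimes1)\Phi_f(u)\neq0$, then the image of $d$ in $H$ lies in a compact set depending only on $f$. We have $(1,u)=d\,(g_{21},g_{22})$. So if such points $u$ tend to infinity, then $g_{21}=d^{-1}$ tends to $0$. Eventually $g_{22}\in\GL_2(\cO_F)$, and so $u^{-1}$ tends to $0$ as well. The claim now follows from \eqref{germ}.

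\medskip
\noindent\textit{Step 2. The map $\Ext^4_{I_1}(E,\pi_{n+1})\to\Ext^4_{I_1}(E,\pi)$ is onto for large $n$.}

Let $0\to\pi\to J^0\to\dots\to J^4\to0$ be a resolution by admissible injective $I_1$-representations. By the Artin--Rees lemma, there is a $c_0$ such that, for $l>0$ and all $t$, cocycles in $J^l[\fm^t]$ are boundaries of elements of $J^{l-1}[\fm^{t+c_0}]$.

Put $t=6p^{n-1}$. A class in $\Ext^4_{I_1}(E,\pi)$ is given by a map from $E$ to $J'^4:=J^4[\fm^t]$. Let $J'^l$ be the preimage of $J'^{l+1}$ in $J^l[\fm^{t+(4-l)c_0}]$. Then $J'^\bullet$ is a resolution of $\pi[\fm^{t+4c_0}]$, so the class comes from this subspace. For large $n$, it lies in $\pi_{n+1}$.

\medskip
\noindent\textit{Step 3. Conclusion.}

The representation $\cB_n$ is a summand of $\sigma$, and $\Ext^5_H(\cA_n,\pi)=0$. So the morphism $\partial:C_n\to\cB_n[1]\to\sigma[1]$ induces a surjection $\Ext^4_H(\sigma,\pi)\to\Ext^5_H(C_n,\pi)$. Thus $\eta$ gives a nonzero form $\eta'$ on $\Ext^4_H(\sigma,\pi)=\Ext^4_{I_1}(E,\pi)$, with $\partial\circ\beta(\eta)=\pm\beta(\eta')$. By Step 2, $\eta'$ is nonzero on $\Ext^4_{I_1}(E,\pi_{n+1})$. By Step 1 and Lemma \ref{duality}, $j\circ\beta(\eta')$ is nonzero in $\Ext^2_{I_1}(\pi_{n+1},E)$.
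\end{proof}

\begin{cor}\label{infinite}
Suppose $\eta\in\Ext^5_H(C_m,\pi)^*$ has nonzero image in $\Xi(W)$. Let $V^{(m)}$ be the extension with class $\beta(\eta)$, and suppose $s:V^{(m)}\to W$ extends $C_m\to W$. Then $s^*:\Ext^1_H(W,W)\to\Ext^1_H(V^{(m)},W)$ has infinite image.
\end{cor}

\begin{proof}
Each map $\Ext^1_H(\pi,W)\to\Ext^1_H(V^{(n)},W)$ has finite kernel and cokernel. So we may replace $V^{(m)}$ by $V=V^{(m+3)}$. By Lemma \ref{criterion}, it suffices to show that $s$ has deep relations.

Suppose not, and take $a,\rho$ as in Lemma \ref{taper}. For large $n$, every relation $z\in\cZ_{n+a+3}$ has $s(z(e))\in W_{e,n}$ for all $e$. So sending $\Sigma z$ to the class of the chain $(s(z_v))_v$ gives a well-defined $K$-map $\Sigma\cZ_{n+a+3}\to C_n$.

By Lemma \ref{taper}(3), we obtain a $K$-map $\tau:(V^{(m+2)})^{K_{n+3}}\to C_n$. By (2), it agrees with the natural map on $C_{m+2}^{K_{n+3}}$. Hence $x\mapsto x-\tau(x)\in V^{(n)}$ defines a $K$-equivariant section of $V^{(n)}\to\pi$ over a subspace which, by (1), contains $\pi_{n+1}$. But $V^{(n)}$ has class $\beta(\eta_n)$, where $\eta_n\neq0$ is the image of $\eta$. This contradicts Proposition \ref{nondeg}.
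\end{proof}

\section{The counterexample}

\subsection{Proof of the theorem}
We show that $\Pi:=\Pi(W)$ is not good. Assume that it is. By the Koszul resolution, $\Pi(\pi)$ is good. Hence so is $\Pi(\sigma)$, for every finite successive extension $\sigma$ of copies of $W$ and $\pi$.

\medskip
\noindent\textit{Step 1. For every extension $0\to W\to Y\to W\to0$, some element of $\ker\beta_Y$ has nonzero image in $\Xi(W)$.}

Choose $X\to Y$ as in Lemma \ref{rigid}, then $X\subset\sigma$ as in Lemma \ref{embed}, and then $E_1,E_2$ as in Lemma \ref{covers}. Let $E\subset E_2$ be the preimage of $X$. For $\eta\in\Xi(E)$, let $\gamma(\eta)\in\Ext^1_H(\pi,X)$ be the image of $\beta_E(\eta)$.

Since $\kappa_\sigma$ dies on $E_1\boxtimes E_2$, naturality of $\kappa$ shows that $\gamma(\eta)$ dies in $\Ext^1_H(E_1,\sigma)$. The group $\Hom_H(E_1,\sigma/X)$ is finite. So, for $\eta$ in a subspace of finite codimension, $\gamma(\eta)$ already dies in $\Ext^1_H(E_1,X)$. It then comes from a map $\ker(E_1\to\pi)\to X$.

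By Lemma \ref{rigid}, these classes have only finitely many images in $\Ext^1_H(\pi,Y)$. So a subspace of finite codimension in $\Xi(E)$ maps into $\ker\beta_Y$. By Lemma \ref{lift}, its image in $\Xi(W)$ is nonzero.

\medskip
\noindent\textit{Step 2. We obtain a contradiction.}

Let $h\in\Ext^1_H(W,W)$, with corresponding extension $Y$. Represent an element given by Step 1 by $\eta\in\Ext^5_H(C_m(Y),\pi)^*$. Let $V$ be the extension of $\pi$ by $C_m(Y)$ with class $\beta(\eta)$. Then $C_m(Y)\to Y$ extends to $V$. The composite $s:V\to Y\to W$ satisfies $s^*h=0$.

As $W$ is cofree, the sequence $0\to C_m\to C_m(Y)\to C_m\to0$ is exact. The map $s$ factors through $V/C_m$, to which Corollary \ref{infinite} applies. Since $\Hom_H(C_m,W)$ is finite, the kernel of
$$s^*:\Ext^1_H(W,W)\longrightarrow\Ext^1_H(V,W)$$
is a closed subgroup of infinite index.

As $h$ varies, only countably many pairs $(V,s)$ occur up to isomorphism. Indeed, for each $m$ the representation $C_m(Y)$ is determined by a finite amount of data, and given it there are finitely many $\eta$ and finitely many $s$. So the profinite group $\Ext^1_H(W,W)$ is a countable union of subgroups of Haar measure zero, which is absurd. \qed

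\subsection{Proof of the corollary}
Emerton's conjecture says that every locally admissible representation embeds in one on which $\cJ^i$ vanishes for $i>0$. This property does not depend on the finite field $k$, as one sees by extending and restricting scalars.

Suppose it holds for all parabolic subgroups of a group $G'$ as in the corollary, and let $Q$ be a parabolic subgroup with the given Levi factor $L$. Let $V$ be a locally admissible representation of $\PGL_4(F)$, and inflate it to $L$. Embed $\Ind_{Q^-}^{G'}(V)$ in an injective locally admissible $I$. Then $V$ embeds in $V':=\ord_Q^{G'}(I)$.

Apply the conjecture to $Q$, and to the parabolic subgroup of $Q$ determined by $P$. The Hochschild--Serre spectral sequence then gives $\cJ^i(V')=0$ for $i>0$, where $\cJ$ is formed with $N\subset L$. The restriction of $V'$ to $\SL_4(F)$ is locally admissible, and the invariants $V''$ of the center form a direct summand containing $V$.

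Induce $V''$ from the image of $\SL_4(F)$, which has finite index in $\PGL_4(F)$. The result is locally admissible and contains $V$. As an $N$-representation it is a sum of $M$-conjugates of $V''$, so it is killed by $\cJ^i$ for $i>0$. Thus the conjecture holds for $\PGL_4(F)$ and $P$, contradicting the theorem. \qed

\end{document}
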